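\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\D}{\partial}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title{Five minimal tori in every Riemannian three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove White's conjecture that every Riemannian three-sphere contains at least five embedded minimal tori. The proof combines min-max theory with a gluing scheme for nested spheres, which is a variational counterpart of the marble trees of Buzano, Haslhofer and Hershkovits \cite{BHH}.
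\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We begin with some background on counting minimal submanifolds of prescribed topology in a sphere with an arbitrary metric.

By the theorem of Lusternik and Schnirelmann, completed by Grayson \cite{Gr}, every Riemannian two-sphere has three simple closed geodesics. Three is the category of the space $\RP^2$ of great circles. One dimension up, the great spheres form an $\RP^3$, and Yau asked for four embedded minimal spheres. Simon and Smith found one \cite{Sm}. Haslhofer and Ketover found a second for generic metrics \cite{HK}. Wang and Zhou obtained four if the metric is bumpy or has positive Ricci curvature \cite{WZ}, and two in general \cite{WZ2}.

The next topological type is the torus. The Clifford tori form the space
\begin{equation}
\mathcal C\cong\RP^2\times\RP^2,
\end{equation}
whose category is five. White found five minimal tori in nearly round three-spheres, and one in every three-sphere of positive Ricci curvature \cite{Wh89,Wh91}. He expected that no assumption is needed.

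\begin{conjecture}[White, 1989]
Every Riemannian three-sphere contains at least five embedded minimal tori.
\end{conjecture}

Chu and Li proved this under positive Ricci curvature \cite{CL}. Under the same assumption, Li and Wang independently found four tori, and nine for bumpy metrics \cite{LW}. Here we prove the conjecture in full.

\begin{maintheorem}
For every smooth Riemannian metric $g$ on $S^3$ there are at least five distinct embedded minimal tori in $(S^3,g)$.
\end{maintheorem}

Without a curvature assumption, a min-max construction for tori may return a stable sphere with multiplicity. If that sphere is degenerate, perturbing the metric does not help, since the tori found can collapse onto it again. For an example, close up a long round cylinder with two convex caps. By the maximum principle every minimal torus runs through the whole cylinder, so no construction with an area bound independent of the length can find one.

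To deal with such metrics we use a scheme resembling that of Buzano, Haslhofer and Hershkovits \cite{BHH}. They replace a two-convex hypersurface by a configuration of spheres (marbles) joined by thin strings. A gluing map, depending smoothly on the configuration, turns it back into one hypersurface, and the topology can then be done in the space of configurations. Trees give spheres, and a single circuit gives a torus \cite{BHH2}. Our marbles are nested spheres of constant mean curvature, our strings are catenoids, and our gluing map controls the first variation of area in place of two-convexity. We do not use mean curvature flow.

Here is an outline. We first show that $(S^3,g)$ contains a \emph{summit} or a \emph{core}. A summit is a degenerate local maximum of area in a foliation by spheres of constant mean curvature. A core is a region with no stable spheres inside and with area increasing inwards from its boundary.

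Near a summit we take $m$ leaves and join consecutive ones by one neck, except for the middle pair, which gets two. Spreading the leaves lowers their area but stretches the necks. For large $m$ this competition creates a mountain pass. A third min-max parameter moves one of the two middle necks around the adjacent necks. We show that the resulting critical configuration lies in the interior of the configuration space. This gives infinitely many minimal tori.

In a core we use min-max theory. We attach long ends to its boundary, and work relative to the tori in which an essential loop has been pinched to a point. A surgery on families shows that no width is the area of a sphere, and a cup product argument gives five different widths.

Several ingredients have predecessors. Joining parallel sheets by catenoids goes back to Kapouleas--Yang \cite{KY} and Wiygul \cite{Wiy}, and the horizontal forces between necks are those of Traizet \cite{Tr}. In our setting there is no symmetry and the number of sheets is unbounded. Wang and Zhou \cite{WZ2} used that a family with $m$ sheets can stay below $m$ times the area of the sphere. Cores and long ends are due to Song \cite{So} and were applied to spheres in \cite{WZ}. The min-max part follows the strategy of Chu and Li \cite{CL}, including their idea of pinching off small handles. Its topological input is a variant of the degree computation of Marques and Neves \cite{MN14}.

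The plan of the paper is the following. Section \ref{s2} proves the dichotomy. Section \ref{s3} constructs the gluing map, and Section \ref{s4} finds the critical configurations. Section \ref{s5} treats pinched tori and surgery, and Section \ref{s6} closes up a core. Section \ref{s7} records the results that we quote for the min-max argument, and Section \ref{s8} concludes.

\section{Stable spheres, summits and cores}\label{s2}

In this section we split the problem into two cases. Minimal surfaces are always closed, connected and embedded, and $|\Sigma|$ denotes area.

A \emph{strip} is a region $S\times I_0\subset S^3$, with $S$ a sphere and $I_0$ a compact interval, on which
\begin{equation}
g=\phi^2dz^2+\gamma_z
\end{equation}
and each leaf $S_z$ has constant mean curvature $H(z)$. The function $f(z)=|S_z|$ satisfies $f'=H\int_{S_z}\phi$. The Jacobi operator maps $\phi>0$ to $-H'$, so a minimal leaf is stable if and only if $f''\geq0$ there.

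Every stable minimal sphere is an interior leaf of a strip. Indeed, its Jacobi operator is onto modulo constants, with kernel spanned by a positive function. By the implicit function theorem, the nearby surfaces of constant mean curvature are exactly the leaves of a foliation.

\begin{definition}[Summit]
A \emph{summit} is a compact interval $P$, possibly a point, in the interior of $I_0$ for some strip, such that $P$ is a component of the set where $f$ attains its maximum $f_0$, and $f''=0$ on $P$.
\end{definition}

\begin{definition}[Core]
A \emph{core} is a compact connected domain $U\subseteq S^3$ whose interior contains no stable minimal sphere, and each of whose boundary components is the leaf $S_0$ of a strip $S\times[0,\delta_0]\subset U$ with $H(0)=0$ and $H>0$ on $(0,\delta_0]$. We allow $U=S^3$.
\end{definition}

\begin{proposition}[Dichotomy]\label{dich}
Every $(S^3,g)$ contains a summit or a core.
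\end{proposition}

\begin{proof}
Let $\mathcal L$ be a maximal family of pairwise disjoint stable minimal spheres. We first show that $\mathcal L$ is compact. Its members have uniformly bounded curvature \cite{Sc}, so sheets that come close are almost parallel. Hence a connected region of small volume bounded by members of $\mathcal L$ is an interval bundle over the surface midway between adjacent sheets. That surface is two-sided, so the region has exactly two boundary components, each a graph of small slope over the other.

Given a sequence of distinct members, consider the balls they bound on the side away from a fixed point. A subsequence of these is disjoint or monotone. The first case is impossible, since the volumes would tend to zero. In the second case the shells between late terms have small volume, so the areas are bounded. Thus a subsequence converges smoothly to a stable minimal sphere. It crosses no member of $\mathcal L$, so it belongs to $\mathcal L$ by the maximum principle and maximality.

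Consequently the members of $\mathcal L$ that come near a given member are exactly the nearby stable minimal leaves of its foliation. Follow this foliation in both directions as long as the leaves are minimal, and then slightly further to a nonminimal leaf. Finitely many of these strips cover $\mathcal L$, and overlapping ones can be merged by uniqueness of the foliation. Between two unstable minimal leaves there is a stable one. So we may trim the strips until the first and last minimal leaves of each belong to $\mathcal L$, the boundary leaves still being nonminimal.

Suppose that $f(t)>\max\{f(s),f(u)\}$ for some $s<t<u$ in one of the strips. Then the maximum of $f$ on $[s,u]$ gives a summit or is nondegenerate. In the latter case the region between the two adjacent minimal leaves is a core, by maximality of $\mathcal L$.

Otherwise each strip has at most one end from which $f$ increases into the strip. The complement of $N$ disjoint strips has $N+1$ components, so one component borders no such end. Extending it to the nearest members of $\mathcal L$ gives a core.
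\end{proof}

\section{Attaching necks to nested spheres}\label{s3}

Throughout this section and the next we fix a strip with a summit $P$. Our aim here is a gluing map, together with estimates for the area of the glued surface. Constants depend only on the strip, and $A\asymp B$ means $cB\leq A\leq CB$. The symbol $o(\cdot)$ refers to $m\to\infty$ and is uniform in all other data.

\begin{lemma}[Choice of scales]\label{scales}
For a sequence of integers $m\to\infty$ there are intervals $P\subset J\subset I=[a,b]$ and numbers $\kappa$ with the following properties, where $V$ is the total variation of $f$ on $I$.
\begin{enumerate}[(1)]
\item $|f'|+|f''|\leq m^{-3/2}$ and $|f'|\leq V^{3/5}$ on $I$.
\item $f\leq f_0-\kappa$ on $I\setminus J$, and $f_0-f$ has mean at least $\kappa$ on every subinterval of $I$ containing $a$ or $b$.
\item $m^{-4}\leq\kappa\leq V$ and $V+|I|\sqrt V=o(m\kappa)$.
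\item If $f'(a)\neq0$, then $f$ increases monotonically by at least $V/3$ between $a$ and $J$, and its variation on $J$ is $o(V)$. The symmetric statement holds at $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Either $P$ is a point at which $f_0-f$ vanishes to finite order $2k\geq4$, or all derivatives of $f$ vanish on $P$, in which case we put $1/k=0$. For small $s>0$ let $J$ be the component of $\{f>f_0-s\}$ containing $P$. To get $I$, extend $J$ on each side up to the first point where $f'=0$ or $f=f_0-s^{0.99}$. Put
\[
m=\lceil s^{1/(2k)-0.51}\rceil,\qquad \kappa=s^{1.002}.
\]
For finite $k$ we have $V\asymp s^{0.99}$, $|I|\asymp V^{1/(2k)}$ and $|f^{(i)}|\leq CV|I|^{-i}$ for $i=1,2$. Moreover $J$ is shorter than both components of $I\setminus J$. The assertions follow by comparing exponents.

In the flat case, $|f'|+|f''|\leq t^{0.999}$ on every interval meeting $P$ on which $f_0-f\leq t$, for small $t$. This follows by interpolation with a bound for $f^{(N)}$, $N$ large, if the interval is longer than $t^{1/N}$, and from Taylor's formula otherwise. So the variation on $J$ is at most $Cs^{0.999}$, and $2s\leq V\leq(2+o(1))s^{0.99}$. Also $f_0-f\geq s/2$ within distance $s^{0.001}/2$ of the ends of $J$. Again the assertions follow.
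\end{proof}

A \emph{configuration} $\xi$ consists of heights $z_1<\dots<z_m$ and positions $p_e\in S$ of $m$ necks $e$. Each gap $j=1,\dots,m-1$ has one neck, except that the gap $j_0=\lfloor m/2\rfloor$ has two, at $q$ and $q'$. We write $p_\pm$ for the positions in the gaps $j_0\pm1$, and
\[
h_j=z_{j+1}-z_j,\qquad L_j=\log(1/h_j),\qquad \phi_e=\phi(p_e,z_j)\ \text{ for $e$ in gap }j .
\]
Two necks are \emph{neighbors} if they lie in the same gap or in adjacent gaps, and in the second case they form a \emph{link}. Their distance $d$ is measured in $\gamma_{z_j}$, where $j$ is the lower gap. Let $R=100(\max\phi/\min\phi)^2$.

\begin{definition}[Controlled configuration]\label{contr}
A configuration is \emph{controlled} if
\begin{enumerate}[(a)]
\item $z_1\geq a$, $z_m\leq b$ and $z_m-z_1\geq m^{-6}$,
\item $h_j\leq m^{-1/4}$ and $R^{-1}\leq h_{j+1}/h_j\leq R$,
\item links between the gaps $j$ and $j+1$ have length at least $L_j^{-3}$, and $d(q,q')\geq L_{j_0}^{-4}$.
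\end{enumerate}
We denote the compact set of controlled configurations by $\mathcal X$.
\end{definition}

On $\mathcal X$ we have $\frac14\log m\leq L_j\leq Cm$. Distant gaps can have very different sizes. Near a given sheet or neck, we write $h$, $L$ and $\tau\asymp h/L$ for the local values, which are well defined up to bounded factors.

\begin{theorem}[Gluing map]\label{glue}
For large $m$ there is a smooth map $\xi\mapsto\Sigma(\xi)$ from $\mathcal X$ to embedded tori such that $E(\xi)=|\Sigma(\xi)|$ has the following properties.
\begin{enumerate}[(1)]
\item If $dE(\xi)=0$, then $\Sigma(\xi)$ is minimal.
\item $E-\sum_jf(z_j)\asymp\sum_jh_j^2/L_j$.
\item There are numbers $\tau_e=(1+o(1))\phi_eh_j/(2L_j)$ and $F_j=(1+o(1))\sum 2\pi\phi_e\tau_e$, where $e$ runs over the necks in gap $j$, such that with $F_0=F_m=0$
\[
\D_{z_j}E=f'(z_j)+F_{j-1}-F_j+O\big((m^{-3/2}+h)\tau\big).
\]
\item Put $c_{ee'}=-1$ for a link and $c_{ee'}=2$ for the two necks in gap $j_0$. Then
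\[
\nabla_{p_e}E=2\pi\sum_{e'}c_{ee'}\tau_e\tau_{e'}\nabla_{p_e}\log d(p_e,p_{e'})+\mathcal R_e,\qquad|\mathcal R_e|\leq C\tau^2L,
\]
summing over the neighbors within distance $1/L$. If $e,e'$ are at most ten gaps apart and both have all their neighbors at distance comparable to $d=o(1/L)$, then $\nabla_{p_{e'}}\mathcal R_e=O(\tau^2L/d)$, and $\nabla_{p_{e'}}\log\tau_{e''}=O(1/(Ld))$ for all $e''$.
\end{enumerate}
\end{theorem}

We first build an approximate solution. The graph $z=z_j+w$ has mean curvature
\begin{equation}\label{graph}
H(z_j)+\mathcal L_jw+O\big(w^2+|\nabla w|^2+(|w|+|\nabla w|^2)|\nabla^2w|\big),
\end{equation}
where $\mathcal L_jw=-\phi^{-1}\Div(\phi^2\nabla w)+H'(z_j)w$. Since $H'=O(m^{-3/2})$, the operator $\mathcal L_j$ is uniformly invertible from $\{\int w\phi=0\}$ to functions modulo constants. Let $G_j(\cdot,p)$ be its Green's function. Thus $\int G_j\phi=0$, the function $\mathcal L_jG_j$ is constant away from $p$, and $G_j=\log r+\mathrm{const}+O(r|\log r|)$ at distance $r$ from $p$. Set
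\[
w_j=\sum_{e\text{ in gap }j-1}t_eG_j(\cdot,p_e)-\sum_{e\text{ in gap }j}t_eG_j(\cdot,p_e).
\]
For $e$ in gap $j$, use $\gamma_{z_j}$-normal coordinates $y$ at $p_e$, with $r=|y|$, and consider the catenoid
\[
r=\tau_e\cosh\big((z-\zeta_e)/t_e\big),\qquad\tau_e=\phi_et_e .
\]
Its ends are $z=\zeta_e\pm t_e\log(2r/\tau_e)+O(\tau^3/r^2)$. We require their constant terms to agree with those of $z_{j+1}+w_{j+1}$ and $z_j+w_j$. This determines $\zeta_e$ and gives
\begin{equation}\label{match}
h_j=2t_e\log(2/\tau_e)+\sum_{e'}a_{ee'}t_{e'},\qquad a_{ee'}=O(\log L),
\end{equation}
where $e'$ runs over $e$ and its neighbors. By the contraction principle in the norm $\sup|t_e|L_j/h_j$, there is a unique solution with $t_e=(1+o(1))h_j/(2L_j)$.

Let $\Sigma_0$ consist of the catenoids for $r\leq\sqrt{\tau_e}$ and the graphs for $r\geq2\sqrt{\tau_e}$, joined by a cutoff. Since $G_j\leq C$, consecutive graphs are at least $h_j/3$ apart outside the discs $r\leq\sqrt{\tau_e}$ of their own gap. So $\Sigma_0$ is embedded. It is a torus, being a connected union of $m$ spheres and $m$ necks. The waists $\{z=\zeta_e\}$ divide it into $m$ \emph{sheets}.

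For a surface $\Sigma$ close to $\Sigma_0$, the sheet $j$ is the graph of a function $u_j$ outside the discs $r\leq h_e$, where $h_e$ is the height of the gap of $e$. Fix a cutoff $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and a bump function $\eta\geq0$ supported in $(1,2)$. Let $\chi_j=\prod\chi(r/h_e)$, over the necks attached to sheet $j$, and let $Y_e=h_e^{-3}\eta(r/h_e)\,y$. Define
\[
C_j=\int_S\chi_j\int_{z_j}^{u_j}\phi\,dA_z\,dz,\qquad C_e=\int(u_{j+1}-u_j)\,Y_e\,dy\quad(e\text{ in gap }j).
\]
We look for a critical point of area under these constraints, that is, a solution of
\begin{equation}\label{EL}
\delta|\Sigma|=\sum_j\lambda_j\,\delta C_j+\sum_e\mu_e\cdot\delta C_e,\qquad C_j=0,\qquad C_e=0 .
\end{equation}
The first equation says that the mean curvature of sheet $j$ is $\lambda_j\chi_j$ plus terms of the form $\pm(1+O(h))\phi_e^{-1}\mu_e\cdot Y_e$.

We write $\Sigma$ as the normal graph of a function $\psi$ over $\Sigma_0$. Extend $r$ to each sheet as a function comparable to the distance to the nearest attached neck. We multiply the mean curvature equation by $r^2$, and measure functions in local H\"older norms for the metric $r^{-2}g$.

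\begin{lemma}[Linear estimate]\label{lin}
Fix $\beta\in[1,2]$. For large $m$, the linearization of \eqref{EL} at $\psi=0$, $\lambda_j=H(z_j)+\mathcal L_jw_j$, $\mu_e=0$ is invertible. If the data are everywhere bounded by $\tau^\beta L^{-10}$, then the solution is everywhere bounded by $C\tau^\beta$.
\end{lemma}

\begin{proof}
The problem has index zero, so it suffices to prove the estimate. If it fails, normalize at a place where $\tau^{-\beta}$ times the solution is largest. We obtain solutions $(\psi,\lambda,\mu)$, with $m\to\infty$, that are bounded on the nearby sheets and do not tend to zero, while the data are $o(L^{-10})$ there. By Schauder estimates it suffices to show that they tend to zero uniformly.

Put $\rho=L^{-100}$. On a neck region $r\leq\rho$ write $r=\tau_e\cosh s$, with $|s|\leq s_0=(1+o(1))L$. The equation becomes
\[
\psi_{ss}+\psi_{\theta\theta}+2\operatorname{sech}^2s\,\psi=k(s)\,\mu_e\cdot(\cos\theta,\sin\theta)+o(L^{-10}),
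\]
where $k$ is an even bump function of one sign and unit size, located at $|s|=\log L+O(1)$. The zeroth Fourier mode of $\psi$ equals
\begin{equation}\label{mode0}
A\tanh s+B(s\tanh s-1)+o(L^{-7})
\end{equation}
in $C^1$. Since it is bounded, $A=O(1)$ and $B=O(1/L)$.

Now apply Green's formula on a sheet with the discs $r\leq\rho^2$ removed, at a point where $r\geq\rho$. The flux of $\psi$ through each boundary circle is $O(1/L)$. The Green's function is $O(\log L)$ there, with scaled gradient $O(\rho)$. The constant source $\lambda_j$ drops out, and $\psi$ has mean $o(1)$ by the constraint. Hence $\psi=o(1)$ for $r\geq\rho$, and then $\lambda_j=o(1)$.

So $\psi=o(1)$ at both ends of each neck region. In \eqref{mode0} this forces $|A|+L|B|=o(1)$. The modes of order at least two are $o(1)$ by the maximum principle for their $L^2(d\theta)$-norm, since $4-2\operatorname{sech}^2s\geq2$. For the first mode, testing against $\operatorname{sech}s$ gives $\mu_e=o(L^{-9})$. Write this mode as $A'\operatorname{sech}s+\tilde\psi$ with $\tilde\psi(0)=0$. The operator $-\D_s^2+1-2\operatorname{sech}^2s$ is coercive on a half-line with Dirichlet condition, so $|\tilde\psi|\leq o(L^{-9})+o(e^{|s|-s_0})$. The constraint $C_e$ now gives $A'/L=o(L^{-9})$. Thus everything tends to zero, a contradiction.
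\end{proof}

\begin{proof}[Proof of Theorem \ref{glue}]
The error of $\Sigma_0$ in \eqref{EL} is at most $\tau^{3/2}L^C$. Indeed, on the catenoids it is $O(\tau r+h^2)$. On the graphs it is $O(h^2+\tau^3/r^2)$ by \eqref{graph}. Where they are joined, the two surfaces differ by $O(\tau^{3/2}L^C)$. Finally $C_j=O(\tau^2)$ and $C_e=0$. The nonlinear terms are bounded by $C/\tau$ times the square of the unknowns. So Lemma \ref{lin} and the contraction principle give a unique small solution $\Sigma=\Sigma(\xi)$, with
\begin{equation}\label{sol}
|\psi|+|\mu_e|\leq\tau^{7/5},\qquad\lambda_j=H(z_j)+O(\tau).
\end{equation}
It is embedded since $\psi=o(\tau)$, and depends smoothly on $\xi$ by the implicit function theorem. On each sheet
\begin{equation}\label{tilt}
\int|\nabla^\Sigma z|^2\asymp\tau^2L,\qquad\int(z-z_j)^2\leq C\tau^2 .
\end{equation}
Differentiating the constraints gives
\begin{equation}\label{env}
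dE=-\sum_j\lambda_j\,\D_\xi C_j-\sum_e\mu_e\cdot\D_\xi C_e,
\end{equation}
where $\D_\xi$ is taken with the surface held fixed.

(1) We have $\D_{z_j}C_j=-\int\chi_j\phi+O(h^2)$, and $\D_{p_e}C_e$ is $(c+o(1))/L$ times the identity, with $c>0$. The remaining derivatives involve only adjacent sheets and necks. They are $O(h^2)$ for $C_j$. For $C_e$ they are $O(\tau^{2/5})$, because $Y_e$ is odd and the catenoid is rotationally symmetric. So if $dE=0$, the equation belonging to the largest multiplier shows that it vanishes.

(2) The integral of the area form $dA_z$ of the leaves over sheet $j$ is $f(z_j)+O(\tau^2)$, by $\D_zdA_z=H\phi\,dA_z$, the constraint $C_j=0$ and \eqref{tilt}. The area of the sheet exceeds this integral by an amount comparable to $\int|\nabla^\Sigma z|^2\asymp h^2/L$.

(3) Let $F_j$ be the flux of $\D_z$ through the waists in gap $j$. Since $\int Y_e=0$, the first variation formula on sheet $j$ reads
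\[
\lambda_j\int\chi_j\phi=\int\Div_\Sigma\D_z+F_{j-1}-F_j .
\]
The metric has no mixed terms, so $\Div_\Sigma\D_z=H\phi+O(|\nabla^\Sigma z|^2)$. By \eqref{tilt} its integral is $f'(z_j)+O(m^{-3/2}\tau+h\tau)$. The other terms in \eqref{env} come from the weights $\chi_i$ and $Y_e$. Their dependence on $\gamma_{z_j}$ contributes $O(\tau^2)$. Their dependence on $h_j$ contributes $o(\tau)$, with opposite signs to $\D_{z_j}E$ and $\D_{z_{j+1}}E$. We absorb this into $F_j$.

(4) Let $d$ be the smaller of $1/L$ and a quarter of the distance from $p_e$ to its nearest neighbor. Let $X$ be a vector field on $S$, supported in $B_d(p_e)$, that equals a constant unit vector $v$ on $B_{d/2}(p_e)$. Move $p_e$, the neck and its two sheets horizontally by the flow of $X$. By \eqref{EL} and \eqref{env}, the derivative of the Lagrangian $|\Sigma|-\sum\lambda_jC_j-\sum\mu_e\cdot C_e$ is $\nabla_{p_e}E\cdot v$.

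Over $B_{d/2}$ the flow changes $\gamma_z$ at rate $O(r+h)$ and $\phi$ at rate $O(1)$, and carries the weights along up to a relative error $O(h)$. So the region $r\leq2h_e$ contributes $O(\tau^2L)$. On the rest of sheet $i$ over $B_d$, the integrand of the Lagrangian is
\[
dA_{z_i}+\int_{z_i}^{u_i}(H-\lambda_i)\phi\,dA_z\,dz+\Big(\sqrt{1+\phi^2|\nabla u_i|^2}-1\Big)dA_{u_i}.
\]
The first two terms contribute $O(h^3)$ and $O(h^2d)$. The third contributes $O(\tau^2L)$ plus the Euclidean integral
\[
\int_{B_d\setminus B_{d/2}}\tfrac12|\nabla U|^2\Div X-\langle\nabla_{\nabla U}X,\nabla U\rangle,\qquad U=\phi_eu_i .
\]
Up to sign and an error $O(\tau L)$, the gradient of $U$ is that of $\tau_e\log r+U_1$. Here $U_1=\sum\pm\tau_{e'}\log|y-p_{e'}|$ runs over the near neighbors attached to this sheet, with the plus sign for a neck in the same gap. For this harmonic function the integral equals $2\pi\tau_e\nabla U_1(0)\cdot v$, by the divergence theorem. Adding the two sheets gives the formula.

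For the last assertion we differentiate the construction in $p_{e'}$. The coefficients in \eqref{match} have derivatives $O(1/d)$, which gives the bound for $\nabla\log\tau_{e''}$. Identify the surfaces $\Sigma_0$ by the flow above and by the coordinates $(s,\theta)$ on the catenoids. Then differentiating the error and the coefficients of \eqref{EL} costs at most a factor $L^C/d$. Lemma \ref{lin}, applied to the differentiated equation, shows that the corrections to $\Sigma_0$ and to the multipliers have derivatives $O(\tau^{1.3}/d)$. Hence, in the moving coordinates on $B_d$, the quantities $z$ and $\lambda_i$ have derivatives $O(\tau/d)$, and $\nabla^\Sigma z$ has derivative $O(\tau/(rd))$. So each error term above loses at most a factor $C/d$.
\end{proof}

\section{Critical configurations}\label{s4}

We now find critical points of $E$ in the interior of $\mathcal X$.

\begin{theorem}[Tori near a summit]\label{summit}
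If $(S^3,g)$ contains a summit, then it contains embedded minimal tori of arbitrarily large area.
\end{theorem}

Let $\vartheta$ be smooth and nonincreasing, with $\vartheta=1$ on $(0,2]$ and $\vartheta=0$ on $[3,\infty)$. We work with
\[
\tilde E=E-\vartheta\big(L_{j_0}^4d(q,q')\big).
\]
Write the conditions of Definition \ref{contr} as $c_i\geq0$, taking logarithms in (b) and (c). Given $m$, choose $\delta>0$ much smaller than all possible $h_j$, and call $c_i$ \emph{active} if $c_i<\delta$.

\begin{proposition}[Min-max configuration]\label{kkt}
For large $m$ there are $\xi\in\mathcal X$ with $\tilde E(\xi)\geq mf_0+cm^{-10}$ and multipliers $\nu_i\geq0$, nonzero only for active constraints, such that $\tilde E-\sum\nu_ic_i$ is critical at $\xi$. Its Hessian is not negative definite on any four-dimensional space annihilated by all active $dc_i$.
\end{proposition}

\begin{proof}
Identify $S$ with the Riemann sphere. We define a three-cell of configurations. The heights are equally spaced, with $(z_1,z_m)$ in the triangle
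\[
z_1\geq a+\delta,\qquad z_m\leq b-\delta,\qquad z_m-z_1\geq2m^{-6}.
\]
On each side of the gap $j_0$ the necks alternate between $0$ and $\infty$, with $p_+=0$ and $p_-=\infty$. Finally $q=1$, and $q'$ runs around the unit circle, starting and ending at distance $\frac32L_{j_0}^{-4}$ from $q$.

We have $E\leq mf_0+o(1)$ on $\mathcal X$, so $\tilde E<mf_0$ at the ends of the path of $q'$. On the first two sides of the triangle, Lemma \ref{scales} gives
\[
E\leq mf_0-m\kappa+CV+C|I|^2/m<mf_0 .
\]
On the third side $E\leq mf_0+Cm^{-12}$.

Fix $z_*\in P$ and consider the map $\mathcal X\to\R^2\times S^1$ given by
\[
\xi\mapsto\Big(z_1,\ z_m-z_1,\ \arg\frac{(q-p_+)(q'-p_-)}{(q-p_-)(q'-p_+)}\Big).
\]
On our cell it takes the value $(z_*,m^{-4},\pi)$ exactly once, transversally and in the interior. So it takes this value on every cell with the same boundary. At such a configuration $\vartheta=0$, since otherwise the cross ratio would be $1+O(1/L)$. Since $f_0-f\leq C|z-z_*|^3$ and $L_j\leq Cm$, it satisfies
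\[
\tilde E\geq mf_0-Cm^{-11}+\frac cm\sum_jh_j^2\geq mf_0+cm^{-10}.
\]

Let $W\geq0$ be smooth and nonincreasing, with $W(0)=2$ and $W=0$ on $[1,\infty)$. Put $B=\sum W(c_i/\delta)$ and choose a regular value $\beta\in(0,1)$. Then $\{B\leq\beta\}\subset\mathcal X$ is a compact manifold with boundary containing our cell. Approximate $\tilde E$ on it by Morse functions. Their sublevel sets change by attaching cells at the interior critical points, and at those critical points on the boundary where the gradient points inwards. Our three-cell cannot be pushed below the level just found, so some such point above that level has index at most three. In the limit we get a critical point of $\tilde E+\lambda B$ with $\lambda\geq0$ and index at most three on $\ker dB$. This gives the assertion, with $\nu_i=-\lambda W'(c_i/\delta)/\delta$.
\end{proof}

We have to show that all multipliers vanish and that $\tilde E=E$ near $\xi$. The lower bound on $\tilde E$ already shows that the constraints on $z_m-z_1$ and on $d(q,q')$ are inactive. We pass to subsequences of $m$ without comment.

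\begin{claim}\label{c1}
Every link not involving $q$ or $q'$ is longer than $L^{-2}$.
\end{claim}

\begin{proof}
Suppose that the link $(e_0,e_1)$ is not, and number the necks $e_0,e_1,\dots$ moving away from the gap $j_0$. Let $d_i$ and $\nu_i$ be the length and the multiplier of the link $(e_i,e_{i+1})$. It pushes its ends apart with force
\[
N_i=(2\pi\tau_{e_i}\tau_{e_{i+1}}+\nu_i)/d_i,
\]
and $N_0\geq c\tau^2L^2$. By Theorem \ref{glue}(4), the equation for $p_{e_1}$ forces $e_2$ to exist and gives $N_1=N_0+O(\tau^2L)$. Continuing, we find ten links with $N_i\asymp N_0$. Whether a link is active or not, $d_i\asymp\max\{\tau^2/N_i,L^{-3}\}$. So all ten lengths are comparable to $d=d_0\leq L^{-2}$.

Consider the motions of $e_1,\dots,e_9$ that preserve these lengths to first order. They form a space of dimension at least eight. For such a motion $v$, the relative displacement $v_i$ of the ends of each link is perpendicular to the link, and $\sum|v_i|^2\geq c|v|^2$. By Theorem \ref{glue}(4), the Hessian in the direction $v$ is
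\[
-(1+o(1))\sum_i\frac{N_i}{d_i}|v_i|^2+O\Big(\frac{\tau^2L}d+\frac{\tau^2}{Ld^2}\Big)|v|^2<0 .
\]
This contradicts Proposition \ref{kkt}.
\end{proof}

\begin{claim}\label{c2}
We have $d(q,q')>3L_{j_0}^{-4}$, and all link multipliers are $O(\tau^2)$. If some link is active, then $F_j\leq(\frac12+o(1))F_{j_0}$ for $j=j_0+1$ or $j=j_0-1$.
\end{claim}

\begin{proof}
Suppose that $d(q,q')\leq3L_{j_0}^{-4}$. Then the links from $q$ and $q'$ push $p_+$ in almost the same direction. By Claim \ref{c1} all other forces on $p_+$ are $O(\tau^2L^2)$, hence so are these two. The same holds for $p_-$. But $q$ is pulled towards $q'$ with force at least $c\tau^2L^4$, and the term $\vartheta$ pulls the same way. So the equation for $q$ fails.

Now suppose that a link is active. Consider the cluster of those points among $q,q',p_\pm$ that stay within $O(L^{-3})$ of it. Links leaving the cluster are inactive and exert forces $o(\tau^2L^3)$. Dilating the cluster therefore gives
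\[
(1+o(1))\sum\nu_i=2\pi\sum c_{ee'}\tau_e\tau_{e'}+o(\tau^2),
\]
with sums over the links and the pairs of neighbors in the cluster. Thus $\nu_i=O(\tau^2)$. Since the left side is nonnegative, the cluster contains both $q$ and $q'$, and a point $p_\pm$ with $\tau_{p_\pm}\leq(1+o(1))\tau_q$. As $\phi$ is almost constant on the cluster, the last assertion follows.
\end{proof}

We turn to the heights. The link constraints depend on $L_j$ and $\gamma_{z_j}$, but by Claim \ref{c2} their contributions can be absorbed into $F_j$ and into the error term of Theorem \ref{glue}(3).

Let $\beta_j\geq0$ be the multiplier of $h_j\leq m^{-1/4}$. Let $\sigma_j$ be the multiplier of $h_{j+1}\leq Rh_j$ minus that of $h_j\leq Rh_{j+1}$, with $\sigma_0=\sigma_{m-1}=0$. Put
\[
T_j=F_j+(\sigma_{j-1}-\sigma_j+\beta_j)/h_j\qquad(1\leq j\leq m-1),
\]
and let $-T_0,-T_m\geq0$ be the multipliers of $z_1\geq a$ and $z_m\leq b$. The equation for $z_j$ is
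\begin{equation}\label{vert}
T_j-T_{j-1}=f'(z_j)+O\big((m^{-3/2}+h)\tau\big).
\end{equation}
Note that $m^{-3/2}h=o(\tau)$, because $L\leq Cm$.

An \emph{increasing run} $[k,l]$ is a maximal interval with $\sigma_k,\dots,\sigma_{l-1}>0$. Along it $h_j$ grows geometrically and $F_j\leq4^{j-l}F_l$. Summing the definition of $T_j$ gives
\begin{equation}\label{run}
T_l\geq F_l,\qquad\sum_{k\leq j<l}h_j(T_j-F_j)<0 .
\end{equation}
Decreasing runs are defined symmetrically. We call an increasing run \emph{exceptional} if $k=1$ and $T_0<0$, and a decreasing run exceptional if it ends at $m-1$ and $T_m<0$.

\begin{claim}\label{c3}
Every run is exceptional.
\end{claim}

\begin{proof}
Otherwise choose a nonexceptional run whose largest gap is largest. By symmetry it is an increasing run $[k,l]$. If $k=1$, put $i=0$. If $k>1$, let $i$ be the largest index below $k$ with $\sigma_{i-1}\geq0$, so that $\sigma_i\leq0$. In both cases $T_i\geq0$. Moreover either $i=k-1$, or a nonexceptional decreasing run starts at $i$ and reaches $k-1$. By our choice, the gaps between $i$ and $l$ have total height $O(h_l)$.

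So the increments \eqref{vert} for $i<j\leq l$ agree up to $o(F_l)$. For $k\leq j<l$ it follows that
\[
T_j\geq\frac{j-i}{l-i}\,T_l-(l-j)\,o(F_l)\geq2^{j-l}F_l-(l-j)\,o(F_l).
\]
Since $F_j\leq4^{j-l}F_l$, the sum in \eqref{run} is positive, a contradiction.
\end{proof}

\begin{claim}\label{c4}
We have $T_0=T_m=0$ and $\beta_j=0$ for all $j$.
\end{claim}

\begin{proof}
Let $[1,l]$ and $[l',m-1]$ be the exceptional runs, with $l=1$ or $l'=m-1$ if they are absent. Then $T_j\geq F_j$ for $l\leq j\leq l'$. Furthermore
\begin{equation}\label{start}
F_l+F_{l'}\leq C\sup_I|f'| .
\end{equation}
For $l=1$ this follows from \eqref{vert} and $T_0\leq0$. For $l>1$ it follows from \eqref{run}, since $T_j\geq T_l-(l-j)(\sup|f'|+o(F_l))$ on the run. The case of $l'$ is symmetric. As $\sum(m^{-3/2}+h_j)\leq C$, Gronwall's inequality for \eqref{vert} now gives $F_j\leq Cm^{-1/2}$ for all $j$. Hence all $\beta_j$ vanish, and $T_j=F_j$ for $l<j<l'$.

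Suppose that $T_0<0$, so that $z_1<a+\delta$. If $f'(a)=0$, then summing \eqref{vert} over $j\leq l$, with geometrically growing errors, gives $F_l\leq T_l\leq o(F_l)$. So $f'(a)\neq0$ and Lemma \ref{scales}(4) applies. By \eqref{start}, $z_{l+1}-a\leq CV^{3/5}\log m$, so $f$ varies by only $o(V)$ on $[a,z_{l+1}]$. In particular these heights lie outside $J$. If $T_m<0$, the same holds at the other end.

Put $\Pi_j=F_j^2\log(1/F_j)\asymp h_j^2/L_j$. For $l+1<j<l'$, equation \eqref{vert} and the mean value theorem give
\[
\Pi_j-\Pi_{j-1}=a_j\big(f(z_j)-f(z_{j-1})\big)+\theta_j\Pi_j+O(m^{-20}),
\]
with $a_j\asymp1$ and $|\theta_j|\leq C(h_j+m^{-3/2}\log m)$. Here the Taylor error $m^{-3/2}h_j^2$ is included in $\theta_j\Pi_j$ if $h_j\geq m^{-10}$, and in the last term otherwise. Since $\sum|\theta_j|\leq C$, we see that $\Pi_j$ is a combination of $\Pi_{l+1}$ and the preceding increments of $f$, with coefficients $\asymp1$, up to an error $o(V)$.

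This has two consequences. First, $\Pi_j\leq CV$ for all $j$, so
\[
\sum_jh_j^2/L_j\leq C|I|\sqrt V=o(m\kappa).
\]
Second, by Lemma \ref{scales}(4), $\Pi_j\geq cV$ and thus $h_j\geq c\sqrt V$ whenever $z_j\in J$ and $j<l'$. So at most $C|I|/\sqrt V+C=o(m)$ heights lie in $J$. Together these give $E\leq mf_0-(1-o(1))m\kappa$, contradicting Proposition \ref{kkt}. The case $T_m<0$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{summit}]
By Claims \ref{c3} and \ref{c4} there are no runs, and $T_j=F_j$ for all $j$. So \eqref{vert} gives
\[
F_{j_0+k}=F_{j_0}+kf'(z_{j_0})+o(F_{j_0})
\]
for each fixed integer $k$. All these numbers are positive, so $f'(z_{j_0})=o(F_{j_0})$ and $F_{j_0\pm1}=(1+o(1))F_{j_0}$. By Claim \ref{c2}, no link is active and $\tilde E=E$ near $\xi$. Thus $dE(\xi)=0$, and $\Sigma(\xi)$ is an embedded minimal torus of area at least $mf_0$.
\end{proof}

\section{Pinched tori and surgery}\label{s5}

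This section sets up the families for the min-max argument. Balls and distances refer to the round metric on $S^3\subset\R^4$. Homology and cohomology have coefficients in $\Z_2$ unless stated otherwise.

\begin{definition}[Pinched torus]
A \emph{pinching map} is a smooth limit $\Phi$ of orientation preserving diffeomorphisms of $S^3$ that is a diffeomorphism over the complement of a finite set. A \emph{pinched torus} is a pair $(T,\Phi)$ with $T\in\mathcal C$, and its surface is $\Sigma=\Phi(T)$. A \emph{family} is a continuous map from a finite complex $X$ to pinched tori, in the smooth topology, for which the finite sets have bounded cardinality.
\end{definition}

Let $A,B$ be the solid tori bounded by $T$, and let $a,b\in H_1(T)$ be their meridians. An open ball $O$ \emph{carries} a class if the class is represented in $T\cap\Phi^{-1}(O)$. Let $\rho_a$ and $\rho_b$ be the infima of the radii of balls carrying $a$ and $b$. Let $\rho_p$ be the infimum of the radii of balls centered at $p$ that carry both. These numbers depend continuously on $(T,\Phi)$.

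We call $\rho=\min\{\rho_a,\rho_b\}$ the \emph{thickness}, and the pinched torus \emph{degenerate} if $\rho=0$. Degeneracy is preserved under composition with pinching maps.

Any ball that carries a nonzero class has radius at least $\rho$. By approximation it suffices to see this when $\Phi$ is a diffeomorphism. Then $O'=\Phi^{-1}(O)$ is a ball, and
\[
H_1(T\cap O')\cong H_1(A\cap O')\oplus H_1(B\cap O')
\]
by Mayer--Vietoris, compatibly with the splitting of $H_1(T)$. So $O$ carries $a$ or $b$. By Loewner's systolic inequality it follows that, for each fixed metric,
\begin{equation}\label{loew}
|\Sigma|\geq c\rho^2 .
\end{equation}

\begin{lemma}[Tori near a sphere are thin]\label{thin}
If pinched tori converge to a smooth embedded sphere $S$ with multiplicity one, both as varifolds and as mod $2$ cycles, then their thickness tends to zero.
\end{lemma}

\begin{proof}
By approximation we may assume that the tori $\Sigma_i$ are smooth. Take a fine triangulation of $S^3$ in which $S$ is a normal surface meeting each edge at most once, and meeting $n$ edges in total. Move the triangulation by a small random rotation. By varifold convergence, the expected number of intersections of $\Sigma_i$ with the edges tends to $n$. By flat convergence, with probability tending to one, each edge meets $\Sigma_i$ and $S$ with the same parity. So for large $i$ there is a transverse position in which every edge meets $\Sigma_i$ and $S$ equally often.

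The intersection of $\Sigma_i$ with the two-skeleton then consists of loops inside faces and a copy of the corresponding graph on $S$. Since $S$ is a sphere, its first homology is generated by cycles lying in single tetrahedra. If one of these is nonzero in $H_1(\Sigma_i)$, we are done. Otherwise, by duality, $H_1(\Sigma_i)$ is generated by cycles that miss the two-skeleton, and these also lie in single tetrahedra.
\end{proof}

\begin{lemma}[Surgery in families]\label{surg}
Suppose that $\rho<r$ on a family over a $d$-dimensional complex, with $r$ small. Then composing with pinching maps deforms it into a degenerate family. During the deformation the thickness stays below $C_dr$. For each fixed metric, the area of each $\Sigma$ grows by at most $C\sup_p|\Sigma\cap B_{C_dr}(p)|$, where $C$ depends on $d$ and the metric.
\end{lemma}

\begin{proof}
Take the barycentric subdivision of a fine triangulation of the complex, and color its vertices by $0,\dots,d$ in the usual way. For each vertex $v$ there is a point $p_v$ such that $B_r(p_v)$ carries a nonzero class on the whole star of $v$. If $v$ has color $i$, put $r_i=4^ir$. Let $f_{v,s}$, $s\in[0,1]$, be radial $3$-Lipschitz maps supported in $B_{2r_i}(p_v)$, starting at the identity, that are diffeomorphisms for $s<1$ and collapse exactly $\bar B_{r_i}(p_v)$ to its center for $s=1$.

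At time $t$ and barycentric coordinates $(t_0,\dots,t_d)$, apply these maps in order of increasing color, with $s=t\min\{1,(d+1)t_i\}$. At $t=1$ some color $i$ has $s=1$. The earlier maps send $B_r(p_v)$ into $B_{r_i}(p_v)$, so an essential cycle is collapsed. The composition is $3^{d+1}$-Lipschitz and supported in $d+1$ balls of radius at most $2r_d$, which gives both estimates.
\end{proof}

Let $\ell$ be the line bundle over $\mathcal C$ associated with exchanging $A$ and $B$. Then
\begin{equation}
\Theta=(\Theta_1,\Theta_2)=\Big(\int_{S^3}\big(\tfrac1{10}-\rho_p\big)_+\,p\,dp,\ \rho_b-\rho_a\Big)
\end{equation}
is a continuous section of $\R^4\oplus\ell$ over any family. Since $a\cdot b=1$, a ball carrying $a$ meets every ball carrying $b$. So the set $\{\rho_p<\frac1{10}\}$ has diameter at most $\frac15$, and $\Theta_1\neq0$ whenever this set is nonempty. It is nonempty if $\rho_a,\rho_b<\frac1{30}$. Hence
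\begin{equation}\label{nonv}
\Theta\neq0\quad\text{whenever}\quad\rho<\tfrac1{30}.
\end{equation}
If a family over $X$ is degenerate on a subcomplex $Z$, then $\Theta$ defines a relative Euler class $u\in H^5(X,Z)$. Let $\alpha,\beta\in H^1(X)$ be the pullbacks of the generators of the two factors of $\mathcal C$, and put
\[
(e_0,\dots,e_4)=(1,\ \alpha,\ \alpha^2,\ \alpha^2\beta,\ \alpha^2\beta^2).
\]

\begin{definition}[Admissible family]
The family is \emph{$k$-admissible} if $u\smile e_k\neq0$ in $H^*(X,Z)$.
\end{definition}

\begin{proposition}[Initial family]\label{init}
Let $g'$ be a metric on $S^3$ in which every smooth quadric has area at most $\Lambda_0$. Then there is a $4$-admissible family with areas at most $\Lambda_0+1$.
\end{proposition}

\begin{proof}
Write $T=\{|x'|=|x''|\}$ and $A=\{|x'|\geq|x''|\}$. Let $R_t$ be the diffeomorphism of $S^3$ induced by $(x',x'')\mapsto(e^tx',e^{-t}x'')$. For $w\in\R^4$ let $D_w$ be the time one gradient flow of $x\mapsto w\cdot x$, which is conformal. The pairs $(T,D_wR_t)$ with $|w|\leq w_0$ and $|t|\leq t_0$ form a family of quadrics over a disc bundle $X$ of $\R^4\oplus\ell$. We take $t_0$ large, and then $w_0$ large.

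For $|w|=w_0$, the map $D_w$ sends the complement of a tiny ball into a tiny ball, so $\rho_a$ and $\rho_b$ are small. For $t=t_0$, the torus $R_tT$ is a thin tube around a great circle. This circle meets the hemisphere $\{w\cdot x\geq0\}$, on which $D_w$ does not expand, so $\rho_a$ is small. Likewise $\rho_b$ is small for $t=-t_0$.

We claim that $\Theta$ is never a negative multiple of $(w,t)$ on $\D X$. If it were, then in each of the three cases both $\rho_a$ and $\rho_b$ would be small. So $\Theta_1$ would be a nonzero negative multiple of $w$, and the ball $B_{3/10}(-w/|w|)$ would carry all of $H_1(T)$. Since $D_w^{-1}$ maps this ball into itself, it would do the same for $R_tT$. This is impossible, because it misses one of the two core circles.

Hence $\Theta$ is linearly homotopic on $\D X$ to the tautological section, and its relative Euler class is the Thom class. The product of the Thom class with $\alpha^2\beta^2$ is nonzero. Finally, attach a collar to $\D X$ carrying the deformation of Lemma \ref{surg}. By \eqref{nonv} the class is unchanged. Quadrics have area $O(r^2)$ in balls of radius $r$, so the areas grow by less than $1$.
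\end{proof}

\begin{lemma}[Triviality near a torus]\label{triv}
If all members of a family are sufficiently close to a smooth embedded torus $\Gamma$, as varifolds and as mod $2$ cycles, then $\alpha=\beta=0$.
\end{lemma}

\begin{proof}
A point of the universal cover $S^2\times S^2$ of $\mathcal C$ is a Clifford torus together with a side $A$ and a generator of $H_1(A;\Z)$. It suffices to make these choices continuously.

Fix curves $c,c'$ on the two sides of $\Gamma$ with linking number one. Let $A$ be the side whose image under $\Phi$ is close in volume to the side of $\Gamma$ containing $c$. Since $\Sigma$ has little area near $c$ and $c'$, most nearby parallels of $c$ miss $\Sigma$ and lie in $\Phi(A)$, and most parallels of $c'$ miss $\Sigma$ and lie in $\Phi(B)$. The preimages of any two such curves avoiding the finite set have linking number one. So the preimage of the first is a generator of $H_1(A;\Z)$ that is independent of all choices and locally constant.
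\end{proof}

\section{Closing up a core}\label{s6}

Here we complete a core to a three-sphere without creating new minimal surfaces in the relevant range of areas.

\begin{proposition}[Long ends]\label{ends}
Let $U$ be a core. There is $\Lambda_0$ such that for every $\Lambda$ there is a metric $\hat g$ on $S^3$ with the following properties.
\begin{enumerate}[(1)]
\item All minimal surfaces of area at most $\Lambda$ lie in an open set isometric to a subset of the interior of $U$.
\item Every smooth quadric has area at most $\Lambda_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $U=S^3$, take $\hat g=g$. Otherwise, near each boundary component write $\gamma_z=e^{\varrho(x,z)}\hat\gamma_z$, where $\hat\gamma_z$ has the area form of $\gamma_0$, so that $\D_z\varrho=H\phi$. Extend $\phi$ and $\hat\gamma_z$ smoothly to $z\leq0$, keeping this area form, and independent of $z$ for $z\leq-1$. Choose $\zeta_n>0$ with $0<\zeta_n'\leq1$ and $\zeta_n(z)=z$ for $z\geq1/n$. Put
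\[
g_n=\phi^2dz^2+e^{\varrho(x,\zeta_n(z))}\hat\gamma_z\qquad(-n\leq z\leq\delta_0).
\]
All leaves have positive mean curvature. At $z=-n$ we attach a ball with a strictly mean convex foliation, by shrinking the leaves rapidly while making them round. These caps can be taken uniformly bi-Lipschitz to a Euclidean ball. By Alexander's theorem the result is a three-sphere. Since $H(0)=0$, the metrics $g_n$ converge in $C^1_{\rm loc}$ to a metric $g_\infty$. It agrees with $g$ to first order on $U$, and it is smooth with minimal leaves on $\{z<0\}$.

(1) Suppose that minimal surfaces $\Sigma_n$ for $g_n$, of area at most $\Lambda$, meet $\{z\leq1/n\}$ in some end. By the maximum principle they are not contained in $\{z<\delta_0\}$. The monotonicity formula holds uniformly, so their diameters are bounded. A subsequence converges, also in the Hausdorff sense, to a stationary integral varifold for $g_\infty$ with compact connected support.

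Let $t\leq0$ be the minimum of $z$ on this support. If $t=0$, the varifold is also stationary for the smooth metric $g$ near $S_0$. In either case it touches the minimal leaf $S_t$ from one side. By the maximum principle for integral varifolds \cite{SW,Wh10}, it is the sum of a multiple of $S_t$ and a varifold with support disjoint from $S_t$. By connectedness its support is $S_t$, a contradiction. So (1) holds for large $n$.

(2) We pull back $g_n$ by a suitable diffeomorphism. Identify the manifold with the round $S^3$ so that $g_n$ is bounded by a fixed multiple of the round metric, except that in each end the middle part $S^2\times[1,2]$ of a round shell $S^2\times[0,3]$ is stretched by a factor at most $Cn$. In this shell we use a diffeomorphism $(x,s)\mapsto(A_sx,s)$, where the $A_s$ are M\"obius transformations, equal to the identity near $s=0$ and $s=3$. If $Q$ is a quadric with slices $Q_s$, then the area of its image in the shell is at most a constant times
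\[
\int_{S^2}\#\{s:(A_s^{-1}y,s)\in Q\}\,dy+\int_0^3\operatorname{length}(A_sQ_s)\,ds+n\int_1^2\operatorname{length}(A_sQ_s)\,ds .
\]
The curves $A_sQ_s$ have bounded degree, so their lengths are bounded.

Choose an algebraic arc $(c(s),s)$, $s\in[1,2]$, that lies on no quadric. Let $A_s$ be a rotation followed by a dilation away from the north pole by the factor $e^{\lambda\chi(s)}$. Here $\chi$ is a cutoff, and on $[1,2]$ we require that $\chi=1$ and that the rotation takes $c(s)$ to the north pole. All these functions can be built from algebraic functions and $\exp$. By o-minimality \cite{Wil}, the first integrand is then bounded independently of $y$, $\lambda$ and $Q$ wherever it is finite, which is almost everywhere.

It remains to see that the last integral tends to zero as $\lambda\to\infty$, uniformly in $Q$. By compactness we may assume that the defining polynomials converge projectively. The limit quadric contains $(c(s),s)$ for only finitely many $s$. For all other $s$ the curves $A_sQ_s$ shrink to the south pole, and dominated convergence applies. Choosing $\lambda$ large in terms of $n$ gives a bound $\Lambda_0$ independent of $n$.
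\end{proof}

\section{Min-max theory}\label{s7}

We collect the known results used in the last section. The first is the Simon--Smith theorem \cite{Sm,CD}, with Ketover's genus bound \cite{Ke} and the multiplicity one theorem of Wang and Zhou \cite{WZ}. We use the form for slices with finitely many singular points, given in \cite{CL} and \cite[Section 2]{CLW}. It applies to our families: area and support vary continuously, and away from boundedly many points the slices are smooth, separating, of genus at most one, and vary smoothly.

\begin{theorem}[Min-max]\label{mm}
Given a metric on $S^3$ and a family of pinched tori, let $\omega$ be the infimum of the maximal area over its deformations by continuous families of ambient isotopies. Assume that $\omega>0$. Let $\mathcal W$ be the set of varifolds $\sum n_i\Gamma_i$ of mass $\omega$, where the $\Gamma_i$ are disjoint minimal surfaces and the $n_i$ are positive integers with $\sum n_i\operatorname{genus}(\Gamma_i)\leq1$.
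\begin{enumerate}[(1)]
\item Some element of $\mathcal W$ has $n_i=1$ for every unstable $\Gamma_i$.
\item Suppose that $\mathcal W$ is finite and all its elements have multiplicity one. Then for every $r>0$ there are $\eta>0$ and a deformed family in which each slice of area at least $\omega-\eta$ is $r$-close to an element of $\mathcal W$, as a varifold and as a mod $2$ cycle.
\end{enumerate}
\end{theorem}

\begin{theorem}[{Local min-max \cite{Wh94,MN21}}]\label{loc}
Let $S$ be a nondegenerate minimal surface of index $k\geq1$. There is a smooth family of diffeomorphisms $F_v$, $v\in\bar B^k$, with $F_0=\mathrm{id}$, such that $v\mapsto|F_vS|$ has negative definite Hessian, and $\max_v|F_v\Sigma|\geq|S|$ for every mod $2$ cycle $\Sigma$ sufficiently close to $S$ in the flat metric.
\end{theorem}

\begin{theorem}[{Compactness \cite{CS,Wh87}}]\label{cpt}
Consider minimal surfaces in $S^3$ of bounded area and genus at most one, for smoothly converging metrics. A subsequence converges to a minimal surface $\Gamma$ with a multiplicity $n$ such that $n\operatorname{genus}(\Gamma)\leq1$. If $n=1$ the convergence is smooth, and if $n\geq2$ then $\Gamma$ is stable.
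\end{theorem}

\section{Proof of the main theorem}\label{s8}

\begin{proof}[Proof of the main theorem]
We may assume that $(S^3,g)$ has only finitely many minimal tori. By Theorem \ref{summit} it has no summit, so by Proposition \ref{dich} it has a core. Let $\Lambda_0$ be as in Proposition \ref{ends}, put $\Lambda=\Lambda_0+2$, and let $\hat g$ be the metric for the area bound $2\Lambda$. Up to this area, $\hat g$ has no stable minimal spheres, and its minimal tori $\Gamma_1,\dots,\Gamma_N$ correspond to distinct minimal tori of $g$. We have to show that $N\geq5$.

We first perturb the metric, as in \cite{CL}. By Theorem \ref{cpt}, the minimal spheres of area at most $2\Lambda$ form a compact set. So they all meet an open set $O$ whose closure misses the $\Gamma_i$. Let $g'$ be close to $\hat g$ and equal to it outside $O$. By Theorem \ref{cpt} again, up to area $\Lambda+1$ the minimal tori of $g'$ are exactly the $\Gamma_i$, and its minimal spheres are unstable and meet $O$.

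For generic such $g'$ these spheres are nondegenerate, hence finite in number. This is White's bumpy metric theorem \cite{Wh91}; perturbations in $O$ suffice because a nonzero Jacobi field cannot vanish on an open set. Small conformal changes near points of $O$ lying on only one sphere vary their areas independently. So we may also assume that the areas of the spheres up to $\Lambda$ are linearly independent over $\mathbb Q$ modulo the span of the $|\Gamma_i|$. From now on we use the metric $g'$.

Let $\omega_k$ be the infimum of the maximal area over all $k$-admissible families. Every such family contains a zero of $\Theta$. So \eqref{loew}, \eqref{nonv} and Proposition \ref{init} give
\[
0<\omega_0\leq\dots\leq\omega_4<\Lambda .
\]
Ambient isotopies preserve admissibility, and only finitely many masses below $\Lambda$ can occur in Theorem \ref{mm}. Hence $\omega_k$ is the min-max value of a single $k$-admissible family. Let $\mathcal W_k$ be the corresponding set of varifolds.

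\begin{claim}\label{d1}
The set $\mathcal W_k$ consists either of a single sphere or of some of the tori $\Gamma_i$, all with multiplicity one.
\end{claim}

\begin{proof}
A minimal sphere of area at most $\Lambda$ meets every other minimal surface. Otherwise we could minimize area in its isotopy class in the region between the two. The infimum is positive, since all competitors separate two fixed open sets. By Meeks--Simon--Yau \cite{MSY} we would obtain a stable minimal sphere of no larger area.

So the varifold given by Theorem \ref{mm}(1) is a single sphere or a single torus, with multiplicity one. The claim now follows from the linear independence of the areas.
\end{proof}

Thus Theorem \ref{mm}(2) applies. Given $r>0$, we obtain after subdivision a $k$-admissible family over $(X,Z)$ and a subcomplex $K$ with two properties. The slices over $K$ are $r$-close to $\mathcal W_k$, and the slices over $Y=\overline{X\setminus K}$ have area less than $\omega_k$.

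\begin{claim}\label{d2}
The set $\mathcal W_k$ consists of tori.
\end{claim}

\begin{proof}
Suppose that it consists of a sphere $S$, which is unstable and nondegenerate. Let $F_v$ be as in Theorem \ref{loc}. For small $r$ and $x\in K$, the function $v\mapsto|F_v\Sigma_x|$ is strictly concave. Its maximum is at least $\omega_k$ and is attained at a unique point $v(x)$, which depends continuously on $x$. On the unit sphere its values are at most $\omega_k-c$, with $c>0$ independent of $r$.

For $x\in K\cap Y$ we have $|\Sigma_x|<\omega_k$, so $v(x)\neq0$. By concavity the area decreases along the ray $-tv(x)/|v(x)|$, $t\in[0,1]$. At its end we apply Lemma \ref{surg}. As $r\to0$, the thickness tends to zero by Lemma \ref{thin}. So does the area added by the surgery, because the surfaces are close as varifolds to the compact family of spheres $F_vS$. For small $r$ we have thus deformed the slices over $K\cap Y$ into degenerate ones, keeping $\rho<\frac1{30}$ and the area below $\omega_k$.

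Attach this homotopy to $Y$ as a collar, to get a complex $X'$. Let $Z'$ be the union of $Z\cap Y$, the part of the collar over $Z$, and the end of the collar. Since $\Theta\neq0$ on $K$, the class $u\smile e_k$ comes from a nonzero class in
\[
H^*(X,K\cup Z)\cong H^*\big(Y,(K\cup Z)\cap Y\big)\cong H^*(X',Z').
\]
Since $\Theta\neq0$ on the collar, this is the class $u\smile e_k$ of the new family. So the new family is $k$-admissible with maximal area below $\omega_k$, a contradiction.
\end{proof}

Finally, let $k\geq1$ and write $e_k=e_{k-1}\smile\theta$ with $\theta\in\{\alpha,\beta\}$. By Claim \ref{d2} and Lemma \ref{triv}, $\theta$ vanishes on $K$ for small $r$, so it lifts to $H^1(X,K)$. If $u\smile e_{k-1}$ vanished on $(Y,Y\cap Z)$, it would lift to $H^*(X,Y\cup Z)$. Then $u\smile e_k$ would come from $H^*(X,X)=0$. Hence the family over $Y$ is $(k-1)$-admissible, and $\omega_{k-1}<\omega_k$.

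So $\omega_0<\dots<\omega_4$, and each of these five numbers is the area of one of the $\Gamma_i$. Therefore $N\geq5$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHH} R.~Buzano, R.~Haslhofer, and O.~Hershkovits. The moduli space of two-convex embedded spheres. {\em J. Differential Geom.}, 118, 2021. arXiv:1607.05604.

\bibitem{BHH2} R.~Buzano, R.~Haslhofer, and O.~Hershkovits. The moduli space of two-convex embedded tori. {\em Int. Math. Res. Not.}, 2019.

\bibitem{CS} H.~I. Choi and R.~Schoen. The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature. {\em Invent. Math.}, 81, 1985.

\bibitem{CL} A.~C.-P. Chu and Y.~Li. Existence of 5 minimal tori in 3-spheres of positive Ricci curvature. arXiv:2409.09315.

\bibitem{CLW} A.~C.-P. Chu, Y.~Li, and Z.~Wang. Min-max theory and minimal surfaces with prescribed genus. arXiv:2507.23239.

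\bibitem{CD} T.~Colding and C.~De Lellis. The min-max construction of minimal surfaces. {\em Surv. Differ. Geom.}, 8, 2003.

\bibitem{Gr} M.~Grayson. Shortening embedded curves. {\em Ann. of Math.}, 129, 1989.

\bibitem{HK} R.~Haslhofer and D.~Ketover. Minimal 2-spheres in 3-spheres. {\em Duke Math. J.}, 168, 2019.

\bibitem{KY} N.~Kapouleas and S.-D. Yang. Minimal surfaces in the three-sphere by doubling the Clifford torus. {\em Amer. J. Math.}, 132, 2010.

\bibitem{Ke} D.~Ketover. Genus bounds for min-max minimal surfaces. {\em J. Differential Geom.}, 112, 2019.

\bibitem{LW} X.~Li and Z.~Wang. Existence of embedded minimal tori in three-spheres with positive Ricci curvature. Preprint, 2024.

\bibitem{MN14} F.~C. Marques and A.~Neves. Min-max theory and the Willmore conjecture. {\em Ann. of Math.}, 179, 2014.

\bibitem{MN21} F.~C. Marques and A.~Neves. Morse index of multiplicity one min-max minimal hypersurfaces and topology. {\em Adv. Math.}, 378, 2021.

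\bibitem{MSY} W.~Meeks, L.~Simon, and S.-T. Yau. Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature. {\em Ann. of Math.}, 116, 1982.

\bibitem{Sc} R.~Schoen. Estimates for stable minimal surfaces in three-dimensional manifolds. {\em Ann. of Math. Stud.}, 103, 1983.

\bibitem{Sm} F.~Smith. {\em On the existence of embedded minimal 2-spheres in the 3-sphere, endowed with an arbitrary Riemannian metric}. PhD thesis, Melbourne, 1982.

\bibitem{SW} B.~Solomon and B.~White. A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals. {\em Indiana Univ. Math. J.}, 38, 1989.

\bibitem{So} A.~Song. Existence of infinitely many minimal hypersurfaces in closed manifolds. {\em Ann. of Math.}, 197, 2023.

\bibitem{Tr} M.~Traizet. An embedded minimal surface with no symmetries. {\em J. Differential Geom.}, 60, 2002.

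\bibitem{WZ} Z.~Wang and X.~Zhou. Existence of four minimal spheres in $S^3$ with a bumpy metric. arXiv:2305.08755.

\bibitem{WZ2} Z.~Wang and X.~Zhou. Existence of two embedded minimal spheres in $S^3$ with an arbitrary metric. arXiv:2607.08631.

\bibitem{Wh87} B.~White. Curvature estimates and compactness theorems in 3-manifolds for surfaces that are stationary for parametric elliptic functionals. {\em Invent. Math.}, 88, 1987.

\bibitem{Wh89} B.~White. Every three-sphere of positive Ricci curvature contains a minimal embedded torus. {\em Bull. Amer. Math. Soc.}, 21, 1989.

\bibitem{Wh91} B.~White. The space of minimal submanifolds for varying Riemannian metrics. {\em Indiana Univ. Math. J.}, 40, 1991.

\bibitem{Wh94} B.~White. A strong minimax property of nondegenerate minimal submanifolds. {\em J. Reine Angew. Math.}, 457, 1994.

\bibitem{Wh10} B.~White. The maximum principle for minimal varieties of arbitrary codimension. {\em Comm. Anal. Geom.}, 18, 2010.

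\bibitem{Wil} A.~Wilkie. Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function. {\em J. Amer. Math. Soc.}, 9, 1996.

\bibitem{Wiy} D.~Wiygul. Minimal surfaces in the 3-sphere by stacking Clifford tori. {\em J. Differential Geom.}, 114, 2020.

\end{thebibliography}

\end{document}
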